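# Completeness of the Bethe Ansatz for the 1-D Hubbard model and the twisted coupled XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bethe Ansatz for the 1-D Hubbard model is complete for every length, every nonzero coupling and all diagonal twists, including the periodic case. The string hypothesis is not used. The Lieb–Wu equations are replaced by a polynomial system whose solutions give exactly the spectrum of the transfer matrix, with multiplicities. For real coupling and unimodular twists, the solutions correspond one to one to the symmetry multiplets, and their Bethe vectors form an orthogonal basis of the highest-weight space. We also prove the norm formula conjectured by Göhmann and Korepin. The results hold equally for the twisted coupled XY model.

## 1 Introduction

The 1-D Hubbard model is a basic solvable model of interacting electrons. Its Bethe Ansatz equations are due to Lieb and Wu [1]; see [2] for a full account. Shastry [3] constructed commuting transfer matrices for the related coupled XY model, and Olmedilla, Wadati and Akutsu [4] gave the fermionic version. Yue and Deguchi [5] obtained an eigenvalue formula for both models, with twists, by the analytic Bethe Ansatz. Ramos and Martins [6] reached the Hubbard formula by the algebraic Bethe Ansatz. These derivations do not decide whether every eigenvalue has this form, or which solutions give eigenvectors.

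Essler, Korepin and Schoutens [7] counted $4^L$ states by assuming the string hypothesis. Direct counts are known for one down spin [8]. For the ground state, Goldbaum [9] showed that the Bethe vector is nonzero for all but finitely many couplings. Maillet, Niccoli and Vignoli [10] proved that the spectrum is simple for generic inhomogeneities and a twist with simple spectrum, and left its characterization open. Ishiyama, Fujimoto and Sasamoto [11] found the propagator on the infinite lattice without using strings. Göhmann and Korepin [12] conjectured a determinant for the norm. To our knowledge, neither this conjecture nor completeness on the finite homogeneous chain has been proved.

The purpose of this paper is to prove both. We take from the theory of rational spin chains the use of a second Baxter polynomial [13], the counting of solutions of Wronskian equations, and the link between norms, Jacobians and simple spectrum [14, 15]. Related recent work treats the XYZ and clock chains [16]. Functional relations of the kind used below occur in the quantum spectral curve of the Hubbard model [17]. What is new is the proof that they describe the finite chain exactly.

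The paper is arranged as follows. Section 2 recalls the two models and the Bethe wave function. Section 3 establishes the eigenvalue formula at weak coupling. Section 4 introduces the polynomial equations and counts their solutions. Section 5 proves completeness (Theorem 1), and section 6 proves the norm formula (Theorem 2). Section 7 shows that no Bethe vector vanishes and that the spectrum is simple in the hermitian case (Theorem 3). Section 8 contains some remarks.

## 2 The two models and the Bethe wave function

In this section we fix the notation and state the known results that we use. Let $L\ge2$ and $u=U/4$. The hamiltonian is

$$H=-\sum_{j=1}^L\sum_{\sigma}(c^\dagger_{j\sigma}c_{j+1,\sigma}+c^\dagger_{j+1,\sigma}c_{j\sigma})+u\sum_{j=1}^L(1-2n_{j\uparrow})(1-2n_{j\downarrow}),\tag{1}$$

with $c_{L+1,\sigma}=\kappa_\sigma c_{1\sigma}$ and $c^\dagger_{L+1,\sigma}=\kappa_\sigma^{-1}c^\dagger_{1\sigma}$. The numbers $u,\kappa_\uparrow,\kappa_\downarrow$ are complex and nonzero. The sector $\mathcal H_{N,M}$ with $N$ electrons and $M$ down spins has dimension $D=\binom L{N-M}\binom LM$.

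Add an auxiliary site $0$. For each spin put

$$\mathcal R_j=(1-n_0)(1-n_j)-n_0n_j+b(n_0-n_j)^2+\gamma(c_0^\dagger c_j+c_j^\dagger c_0),\qquad\gamma^2=1+b^2.\tag{2}$$

This operator performs the substitution $c_0^\dagger\to bc_0^\dagger+\gamma c_j^\dagger$, $c_j^\dagger\to\gamma c_0^\dagger+bc_j^\dagger$. The L-operator and the transfer matrix are

$$\mathcal L_j=\mathcal R_{j\uparrow}\mathcal R_{j\downarrow}\,w^{(n_{0\uparrow}-n_{0\downarrow})^2},\qquad t=\mathrm{str}_0\big(\kappa_\uparrow^{-n_{0\uparrow}}\kappa_\downarrow^{-n_{0\downarrow}}\mathcal L_L\cdots\mathcal L_1\big),\tag{3}$$

where $(w-w^{-1})(b+b^{-1})=4u$. Up to a scalar, $\mathcal L_j$ is equation (4.8) of [18]. Its R-matrix conserves both particle numbers. Hence the operators $t$ with fixed $u,\kappa$ commute with each other and with $H$.

We write $s(z)=(z-z^{-1})/2i$ and $\hat z=-1/z$, so that $s(\hat z)=s(z)$. We also write $f^\pm(s)=f(s\pm iu)$. The constraint on $b,w$ becomes

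$$p=bw,\quad q=b/w,\qquad s(p)=v-iu,\quad s(q)=v+iu.\tag{4}$$

The curve of points $(p,q)$ is irreducible, because the two double covers of the $v$-line have different branch sets.

**The coupled XY model.** Order the up modes before the down modes. After applying $\mathcal L_j$, place the auxiliary mode of each spin just after site $j$. The sign in (2) then disappears, and $t$ becomes the transfer matrix of two six-vertex models with weights $(1,b,\gamma)$. A horizontal bond carrying exactly one particle has weight $w$. A particle of spin $\sigma$ on the closing bond has weight $(-1)^{N_\sigma-1}/\kappa_\sigma$.

This is the twisted coupled XY model, in agreement with [5]. We work sector by sector, so our results also cover twists that depend on the particle numbers.

Complementing the horizontal occupations exchanges the weights $1$ and $b$ and transposes $t$. Thus

$$t(b,w;\kappa)^T=(-1)^N\frac{b^{2L}}{\kappa_\uparrow\kappa_\downarrow}\,t(b^{-1},w;\kappa^{-1}).\tag{5}$$

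Complementing all occupations replaces $N_\sigma,\kappa_\sigma$ by $L-N_\sigma,(-1)^L/\kappa_\sigma$ and multiplies $t$ by a constant. Together with spin reversal, this allows us to assume $2M\le N\le L$ throughout.

**Symmetry.** Put $\alpha=(-1)^L/(\kappa_\uparrow\kappa_\downarrow)$. Let $\epsilon_1=1$ if $\kappa_\uparrow=\kappa_\downarrow$, and let $\epsilon_2=1$ if $\alpha=1$; otherwise these numbers are $0$.

If $\epsilon_1=1$, then $t$ and $H$ commute with the total spin. By (2), $\mathcal L_j$ anticommutes with $c_{0\downarrow}c_{0\uparrow}-c_{j\downarrow}c_{j\uparrow}$ and with its adjoint. So if $\epsilon_2=1$, the operators $\eta=\sum_j(-1)^jc_{j\downarrow}c_{j\uparrow}$ and $\eta^\dagger$ anticommute with $t$ and commute with $H$ (compare [18]).

The *highest-weight space* $\mathcal K_{N,M}\subset\mathcal H_{N,M}$ consists of the vectors killed by $S^+$ if $\epsilon_1=1$, and by $\eta$ if $\epsilon_2=1$. The sector is the direct sum of the spaces $(S^-)^i(\eta^\dagger)^j\mathcal K_{N-2j,M-i-j}$, where $i=0$ unless $\epsilon_1=1$, and $j=0$ unless $\epsilon_2=1$. Subtracting dimensions of adjacent sectors gives

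$$\dim\mathcal K_{N,M}=\frac{(L+\epsilon_1+\epsilon_2)!\;L!\;d_1^{\epsilon_1}d_2^{\epsilon_2}}{M!\,(M+d_1)!\,(M+d_2)!\,(M+d_1+d_2)!},\tag{6}$$

where $d_1=N-2M+\epsilon_1$, $d_2=L-N+\epsilon_2$ and $0^0=1$.

**The wave function.** Put $z_j=e^{ik_j}$, $s_j=\sin k_j$, $e(\xi)=(\xi-iu)/(\xi+iu)$ and

$$P(z)=\prod_{j=1}^N(z-z_j),\qquad\Phi(s)=\prod_{j=1}^N(s-s_j),\qquad Q(s)=\prod_{l=1}^M(s-\lambda_l).$$

For a set $I$ of indices, $z_I=\prod_{j\in I}z_j$. We use the basis $c^\dagger_{x_1\sigma_1}\cdots c^\dagger_{x_N\sigma_N}|0\rangle$ with $x_1\le\dots\le x_N$, and with $\uparrow$ before $\downarrow$ on a doubly occupied site. The Bethe vector has the components

$$\psi(x,\sigma)=\sum_{\pi\in S_N}\mathrm{sgn}\,\pi\;\varphi_\pi(\sigma)\prod_jz_{\pi j}^{x_j},\tag{7}$$

$$\varphi_\pi(\sigma)=\sum_{\rho\in S_M}\prod_{l<m}\frac{\lambda_{\rho l}-\lambda_{\rho m}-2iu}{\lambda_{\rho l}-\lambda_{\rho m}}\prod_l\Big[\frac{2iu}{\lambda_{\rho l}-s_{\pi y_l}+iu}\prod_{j<y_l}e(\lambda_{\rho l}-s_{\pi j})\Big],\tag{8}$$

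where $y_1<\dots<y_M$ are the places of the down spins in $\sigma$. The Lieb–Wu equations are

$$z_j^L=\tau_j,\qquad\tau_j:=\kappa_\uparrow\prod_le(\lambda_l-s_j),\tag{9}$$

$$\prod_je(\lambda_l-s_j)=\frac{\kappa_\downarrow}{\kappa_\uparrow}\prod_{m\ne l}\frac{\lambda_l-\lambda_m-2iu}{\lambda_l-\lambda_m+2iu}.\tag{10}$$

We call $(k,\lambda)$ *regular* if the $z_j$ are distinct, and the $2M$ numbers $\lambda_l\pm iu$ are distinct and differ from all $s_j$. Put $\chi_j=Lk_j+i\log\tau_j$. Let $\vartheta_l$ be $-i$ times the logarithm of the left side of (10) divided by the right side.

A star denotes the substitution $(k,\lambda,\kappa)\to(-k,-\lambda,\kappa^{-1})$, which preserves (9) and (10). The pairing $(\cdot,\cdot)$ is the sum of products of components, without complex conjugation.

We use three standard facts. For the first two see [2, chapter 3], and [19] for twists.

(a) Let $\mathcal P$ exchange two spins, and put $\delta=s_{\pi j}-s_{\pi(j+1)}$. Then

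$$\varphi_{\pi\cdot(j,j+1)}=\frac{\delta\,\mathcal P_{j,j+1}+2iu}{\delta+2iu}\,\varphi_\pi.\tag{11}$$

For any amplitudes obeying (11), the function (7) solves the Schrödinger equation on $\mathbb Z$, with energy $-\sum_j(z_j+z_j^{-1})$ plus a constant.

(b) If (10) holds and $\pi'=(\pi N,\pi1,\dots,\pi(N-1))$, then

$$\tau_{\pi N}\,\varphi_\pi(\sigma_1,\dots,\sigma_N)=\kappa_{\sigma_N}\varphi_{\pi'}(\sigma_N,\sigma_1,\dots,\sigma_{N-1}).\tag{12}$$

Moreover, $\varphi_{\rm id}$ is an eigenvector of the XXX transfer matrix with twist $\mathrm{diag}(\kappa_\uparrow^{-1},\kappa_\downarrow^{-1})$ and L-operators $(v-s_j-iu+2iu\mathcal P_{0j})/(v-s_j+iu)$. Its eigenvalue is

$$\Theta(v)=\frac{Q(v-2iu)}{\kappa_\uparrow Q(v)}+\frac{\Phi^-(v)}{\Phi^+(v)}\,\frac{Q(v+2iu)}{\kappa_\downarrow Q(v)}.\tag{13}$$

If (9) also holds, then $H\psi=E\psi$ with $E=-\sum_j(z_j+z_j^{-1})+u(L-2N)$.

(c) If (10) holds, Korepin's norm formula for the XXX chain [20] gives, for every $\pi$,

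$$(\varphi_\pi^*,\varphi_\pi)=K\det\frac{\partial\vartheta}{\partial\lambda},\qquad K=(2u)^M\prod_{l<m}\Big(1+\frac{4u^2}{(\lambda_l-\lambda_m)^2}\Big).\tag{14}$$

In our conventions, the four-term eigenvalue of [3, 5, 6] reads

$$\Lambda=b^N\frac{P(\hat q)}{P(p)}\Big[1-p^L\,\Theta(v)+\frac{(pq)^L}{\kappa_\uparrow\kappa_\downarrow}\frac{\Phi^-(v)}{\Phi^+(v)}\Big].\tag{15}$$

We do not assume this formula.

## 3 A weak-coupling analysis of the eigenvalue

In this section we construct a basis of Bethe vectors for small $u$ and prove that they satisfy $t\psi=\Lambda\psi$.

**The solutions.** Let $\kappa_\uparrow\ne\kappa_\downarrow$ and let the $s_j$ be distinct. Substitute $\lambda_l=s_l+iu\mu_l$ in (10). At $u=0$ the equations become $(\mu_l-1)/(\mu_l+1)=\kappa_\downarrow/\kappa_\uparrow$. They therefore have a solution $\mu(z,\kappa,u)$ which is holomorphic near $u=0$ and independent of $L$. For $l\le M<j$ it gives

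$$\frac{\tau_l}{\kappa_\downarrow}=1+\sum_{j'>M}\frac{2iu}{s_l-s_{j'}}+O(u^2),\qquad\frac{\tau_j}{\kappa_\uparrow}=1-\sum_{l'\le M}\frac{2iu}{s_{l'}-s_j}+O(u^2).\tag{16}$$

Assume also that none of $\kappa_\uparrow^2,\kappa_\downarrow^2,\kappa_\uparrow\kappa_\downarrow$ equals $\pm1$. Then $s$ takes distinct values at the $L$-th roots of $\kappa_\uparrow$ and $\kappa_\downarrow$. Choose $M$ roots of $\kappa_\downarrow$ and $N-M$ roots of $\kappa_\uparrow$. By the implicit function theorem, each choice $z^0$ extends to a solution $z(u)$ of (9), which is regular for small $u\ne0$.

As $u\to0$, the vector (8) tends to $(1-\kappa_\downarrow/\kappa_\uparrow)^M$ times the basis vector with down spins at the places $\pi^{-1}1,\dots,\pi^{-1}M$. Hence the $D$ Bethe vectors tend to the free Slater determinants, and they form a basis for small $u$.

**Expansion of $t\psi$.** Fix $0<b<1$ and take the branch with $w=1$ at $u=0$. Let $z_j$ and $\kappa_\sigma$ be near the unit circle. An auxiliary state with $\nu=0,1,2$ particles crosses an empty site with weight $\omega_\nu=1,p,pq$ respectively.

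Consider a component of $t\psi$ with occupied sites $x_1<\dots<x_r$ and prescribed contents. Fix $\pi$ and $\sigma$ in (7), and apply $\mathcal L_1,\mathcal L_2,\dots$ in turn. Record the auxiliary state and the number $j$ of incoming electrons already passed. The plane wave is accounted for by giving the next site the factor $z_{\pi(j+1)}\cdots z_{\pi N}$.

A site that is empty in the outgoing state acts on these data by a fixed triangular matrix. This matrix conserves $\nu-j$. Its diagonal blocks are the scalars $\omega_\nu z_{\pi(j+1)}\cdots z_{\pi N}$, whose moduli are close to $b^\nu$. So it has holomorphic spectral projectors for each value of $\nu-j$.

Insert these projectors in the $r+1$ gaps, and replace each $z_j^L$ by $\tau_j$. On solutions of (9) we obtain

$$\big((t-\Lambda)\psi\big)(x)=\sum_\zeta\zeta_1^{x_1}\cdots\zeta_r^{x_r}\sum_{\nu=0}^2\omega_\nu^L\,f_{\zeta\nu}(z,\kappa,u).\tag{17}$$

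The sum is finite. The $f_{\zeta\nu}$ are holomorphic near $u=0$ and independent of $L$ and $x$. Each $\zeta_i$ is a monomial $z_I\omega_\nu/\omega_{\nu'}$, where $\nu'-\nu$ equals $|I|$ minus the occupation of $x_i$.

**One coefficient.** Take $r=N$ and consider the coefficient of $z_1^{x_1}\cdots z_N^{x_N}$ in $t\psi$. It requires $\pi={\rm id}$ and the same $\nu$ in all gaps. By triangularity it is a product of one-electron factors, as on the infinite line [21].

The incoming electron sits at the outgoing site, to its left, or to its right. The last two cases give geometric series in the distance. With $r_+=\omega_{\nu+1}/\omega_\nu$ and $r_-=\omega_\nu/\omega_{\nu-1}$, the three contributions are

$$\ell_\nu(z)=\Big(b+\frac{\gamma^2}bX_\nu\Big)+\frac{\gamma^2}b(1+X_\nu)\frac{r_+}{z-r_+}+\frac{\gamma^2}bX_\nu\frac z{r_--z}.\tag{18}$$

Here $X_\nu=0,-\mathcal P,-1$ is the fermionic exchange of the electron with the auxiliary state, and terms with zero coefficient are omitted. Using (4) we find

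$$\ell_0=b\,\frac{z-\hat q}{z-p},\qquad\ell_2=b\,\frac{z-\hat p}{z-q}=\ell_0\,e(v-s(z)),\qquad\ell_1=\mathcal P\ell_0+(1-\mathcal P)\ell_2.$$

Thus $\ell_1/\ell_0$ is the XXX L-operator in (b). After the twisted supertrace, the coefficient equals $\Lambda\varphi_{\rm id}$.

**The other coefficients.** Let $L$ be prime. Different sets of $L$-th roots of unity of equal size have different sums. So for a dense set of unimodular twists, $H$ has simple spectrum in the sector at $u=0$ for all primes $L>N$. Fix such twists. Since $[t,H]=0$, each $\psi$ is an eigenvector of $t$ for small $u$.

Suppose that the products $z^0_I$ are distinct. The tuples $\zeta$ are then distinct for small $u\ne0$, because $p/q=w^2\ne1$. For large $L$ their exponentials are linearly independent. The coefficient just computed shows that the eigenvalue is $\Lambda$. Therefore $\sum_\nu\omega_\nu^Lf_{\zeta\nu}=0$ along $z(u)$.

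Assume that for some $\zeta$ the three functions $f_{\zeta\nu}$ do not all vanish identically near a point of the torus $|z_j|=1$. Let $u^m$ be the lowest power that occurs in them, with coefficients $g_\nu(z)$. Then

$$\sum_\nu b^{\nu L}g_\nu(z^0)=0.$$

Take the least $\nu$ with $g_\nu\not\equiv0$ and divide by $b^{\nu L}$. Let $L\to\infty$ through primes, with $z^0$ tending to a generic point of the torus. We find that $g_\nu$ vanishes on an open part of the torus, and hence identically. This is a contradiction.

So all $f_{\zeta\nu}$ vanish, and by analyticity they also vanish for nearby complex $\kappa$ and $b$. They do not depend on $L$. Hence, for every $L$, *there is an open set of parameters on which $D$ regular solutions give a basis of vectors with $t\psi=\Lambda\psi$.*

## 4 Polynomial Bethe Ansatz equations

In this section we write the equations in a form that remains valid for singular roots, and we count the solutions.

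By a *solution of type $(N,M)$* we mean a triple $(P,Q,\tilde Q)$ of polynomials with the following properties. The polynomials $P$ and $Q$ are monic of degrees $N$ and $M$, with $P(0)\ne0$, and

$$\kappa_\downarrow Q^-\tilde Q^+-\kappa_\uparrow Q^+\tilde Q^-=\Phi,\tag{19}$$

$$P(z)\ \text{ divides }\ F_1=z^LQ^--\kappa_\uparrow Q^+\ \text{ and }\ F_2=z^L\tilde Q^--\kappa_\downarrow\tilde Q^+.\tag{20}$$

In (20) we put $s=s(z)$ and divide Laurent polynomials. If $\epsilon_1=1$, we identify $\tilde Q$ with $\tilde Q+\mathrm{const}\cdot Q$.

Write $\tilde Q=hQ+R$ with $\deg R<M$, and put $r=\kappa_\downarrow h^+-\kappa_\uparrow h^-$. Equation (19) becomes

$$\Phi=rQ^+Q^-+\kappa_\downarrow Q^-R^+-\kappa_\uparrow Q^+R^-.\tag{21}$$

So $r$ is monic of degree $N-2M$. It determines $h$, of degree $d_1$, if we require $h(0)=0$ when $\epsilon_1=1$. The unknowns $(P,Q,R,r)$ are thus the same for all twists. From (21),

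$$\Phi(\lambda_l+iu)=-\kappa_\uparrow Q(\lambda_l+2iu)R(\lambda_l),\qquad\Phi(\lambda_l-iu)=\kappa_\downarrow Q(\lambda_l-2iu)R(\lambda_l).\tag{22}$$

For regular roots, (19)–(20) are equivalent to (9)–(10). Indeed, the two values of $R(\lambda_l)$ in (22) agree exactly when (10) holds, and they then determine $R$ and $r$. The condition $F_1(z_j)=0$ is (9). The condition $F_2(z_j)=0$ follows from $\tilde Q^-F_1-Q^-F_2=\Phi$.

**A square system.** For every solution, $Q$ and $R$ are coprime. To see this, let $\lambda$ be a common root of $Q$ and $\tilde Q$. By (19), $\lambda+iu=s_j$ for some $j$. By (20), $\lambda+2iu$ is again a common root. This would give infinitely many roots.

There are therefore unique polynomials $S,V$ with $QV-RS=1$ and $\deg S<M$. Define

$$\mathbf Q_0=\begin{pmatrix}Q&R\\S&V\end{pmatrix},\qquad W=\mathbf Q_0^+\begin{pmatrix}\kappa_\uparrow&r\\0&\kappa_\downarrow\end{pmatrix}(\mathbf Q_0^-)^{-1}.$$

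The entry $W_{12}$ is the right side of (21). The row $(F_1,F_2)$ equals $(z^L-W_{11},-W_{12})$ times a polynomial matrix of determinant $1$. Hence our equations are equivalent to

$$W_{12}=\Phi,\qquad P\mid z^L-W_{11}.\tag{23}$$

These are $2N$ equations for the $2N$ free coefficients of $(P,Q,R,r)$. The *multiplicity* of a solution is its multiplicity as a zero of (23).

Next we eliminate $P$. Given $(Q,R,r)$, a suitable $P$ exists exactly when $W_{12}$ divides $(z^L-W_{11})(\hat z^L-W_{11})$. In that case there are finitely many choices, made among the roots of $z^L-W_{11}$.

Put $T(s)=z^L+\hat z^L$. Modulo $W_{12}$ we have $\alpha W_{11}W_{22}\equiv(-1)^L$, so $W_{11}$ is invertible. The condition becomes

$$W_{12}\mid T-W_{11}-\alpha W_{22}.\tag{24}$$

This is a system of $N$ equations in $N$ unknowns.

**The number of solutions of (24).** Since $W_{11}$ and $W_{22}$ have degree less than $L$, the quotient in (24) has degree $L-N$ and leading coefficient $(2i)^L$. Write it as $\alpha g^+-g^-$, with $\deg g=d_2$, and with $g(0)=0$ if $\epsilon_2=1$. Put

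$$\mathbf Q=\begin{pmatrix}1&0\\g&1\end{pmatrix}\mathbf Q_0\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad A=\mathrm{diag}(1,\alpha),\qquad B=\mathrm{diag}(\kappa_\uparrow,\kappa_\downarrow).$$

The first row of $\mathbf Q$ is $(Q,\tilde Q)$, and (24) turns into

$$\det\mathbf Q=1,\qquad\mathcal T:=\mathrm{tr}\big(A\,\mathbf Q^+B\;\mathrm{adj}\,\mathbf Q^-\big)=T.\tag{25}$$

We have used only invertible linear systems and division by monic polynomials, so multiplicities are preserved.

The entries of $\mathbf Q$ have degrees $M$, $M+d_1$, $M+d_2$, $M+d_1+d_2$. Their leading coefficients are fixed and nonzero, and they cancel in the determinant. Give $s$ weight $1$, and give the coefficient $k$ places below a leading one weight $k$. The conditions $h(0)=0$ and $g(0)=0$, when present, remove unknowns of weights $d_1$ and $d_2$.

The determinant gives equations of weights $1,\dots,L+\epsilon_1+\epsilon_2$. If $\epsilon_1+\epsilon_2>0$, subtract from both sides of the trace equation the constant $\kappa_\uparrow+\alpha\kappa_\downarrow$, writing it on the left as

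$$\tfrac12(\kappa_\uparrow+\alpha\kappa_\downarrow)(\det\mathbf Q^++\det\mathbf Q^-).$$

The new left side vanishes when the shift $u$ is set to zero. If $\epsilon_1=\epsilon_2=1$, it equals $-\kappa_\uparrow\det(\mathbf Q^+-\mathbf Q^-)$ and vanishes to second order. So in all cases it has weight $L$. Its coefficient of $s^L$ is a constant, equal to $(2i)^L$ by our choice of leading coefficients. The trace therefore gives equations of weights $1,\dots,L$.

We claim that the top-weight parts of these equations vanish together only at the origin. The first group says that $\det\mathbf Q=0$. So $\mathbf Q_{ij}=X_iY_j$ with polynomials $X_i,Y_j$, and

$$\mathcal T=(\alpha X_2^+X_1^--X_1^+X_2^-)(\kappa_\downarrow Y_2^+Y_1^--\kappa_\uparrow Y_1^+Y_2^-).$$

The second group says that the lowest-order term in $u$ of this product is a nonzero multiple of $s^L$. So the lowest-order term of each factor is a monomial.

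If $\alpha\ne1$, the first factor gives $X_1X_2$, and both $X_i$ are monomials. If $\alpha=1$, it gives the Wronskian of $X_1,X_2$. The two orders of vanishing at $0$ in their span then have the same sum as the two degrees, so they equal the degrees. The span is thus spanned by monomials, and $g(0)=0$ makes each $X_i$ a monomial. The same argument applies to $Y_j$. This proves the claim.

By the weighted Bézout theorem, the number of solutions with multiplicity is the product of the weights of the equations divided by that of the unknowns. This is exactly (6).

**The number of solutions of (23).** The solutions of (23) and (24) are isolated zeros of square systems. Their multiplicities are therefore conserved under small changes of $(u,\kappa)$ [22]. On the connected region $\epsilon_1=\epsilon_2=0$ the count for (24) is always $D$, so no solution escapes there.

Let $\Omega$ be the part of this region where (24) has $D$ distinct solutions, each with these properties:

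- $W_{12}$ has simple roots, and $z^L\ne\hat z^L$ at each of them;
- the roots are regular, and $\det\partial\vartheta/\partial\lambda\ne0$.

The complement of $\Omega$ is analytic, and $\Omega$ is nonempty by section 3. Hence $\Omega$ is connected and dense.

On $\Omega$, each root of $W_{12}$ determines one $z_j$ through $z_j^L=W_{11}(s_j)$, and $P\mapsto\Phi$ is locally invertible. So (23) has $D$ simple solutions there.

Now approach any parameter from $\Omega$. Bounded $s_j$ give bounded $z_j^{\pm1}$. Thus the multiplicity of a solution of (24) is the sum of the multiplicities of the solutions of (23) above it. We conclude that *there are exactly $\dim\mathcal K_{N,M}$ solutions of type $(N,M)$, counted with multiplicity, and each is a limit of solutions over $\Omega$.*

## 5 Completeness for the Hubbard model

In this section we identify the solutions with the spectrum. We first rewrite $\Lambda$ so that it has no poles at the Bethe roots.

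Let $\mathbf y=(Q,\tilde Q)$ and $F=(F_1,F_2)=z^L\mathbf y^--\mathbf y^+B$. Let $\wedge$ denote the determinant of two rows. We have $P(z)P(\hat z)=c_0\Phi(s)$ with $c_0=(-2i)^N\prod_jz_j$. Put $f=\sqrt{c_0}\,F/P$, which is a row of Laurent polynomials. Then

$$f(z)\wedge f(\hat z)=\hat z^L-z^L,\qquad\Lambda=b^N\,f(p)B^{-1}\wedge f(q).\tag{26}$$

The first identity follows from $\mathbf y^-\wedge\mathbf y^+B=\Phi$. For the second, put $\mathbf y_k=\mathbf y(v+2iuk)B^k$. Equation (19) and the linear relation among three rows give

$$\mathbf y_0\wedge\mathbf y_1=\Phi^+,\qquad\mathbf y_{-1}\wedge\mathbf y_0=\frac{\Phi^-}{\kappa_\uparrow\kappa_\downarrow},\qquad\mathbf y_{-1}\wedge\mathbf y_1=\Phi^+\Theta.$$

Hence $F(p)B^{-1}\wedge F(q)=(p^L\mathbf y_{-1}-\mathbf y_0)\wedge(q^L\mathbf y_0-\mathbf y_1)$ is $\Phi^+(v)$ times the bracket in (15). This gives (26). In particular, $\Lambda$ depends continuously on the solution.

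**The eigenvalue determines the solution.** Take two solutions with the same $L,u,\kappa$ and with $N'=N+2j$. Suppose that $\Lambda'=(-1)^j\Lambda$ on the curve (4). We show that they coincide. We may assume $\deg\mathbf y'\le\deg\mathbf y$.

By the first identity in (26), there is a rational matrix $G(s)$ with $z^jf'(z)=f(z)G(s)$ and $\det G=(-1)^j$. Apply the second identity at $(p,q)$, $(\hat p,q)$, $(p,\hat q)$ and $(\hat p,\hat q)$. This gives $BG^-=G^+B$. A rational function proportional to its own shift is constant. So $G$ is constant and commutes with $B$.

Write $\mathbf y'G^{-1}=\beta\mathbf Q$ with a polynomial row $\beta$. By (25), the matrix $z^L\mathbf Q^--A\mathbf Q^+B$ has determinant $z^{2L}-Tz^L+(-1)^L=0$. Both of its rows are thus proportional to $F(z)$, and so is $F'G^{-1}$. Therefore

$$F'G^{-1}-\beta^-(z^L\mathbf Q^--A\mathbf Q^+B)=(\beta^-A-\beta^+)\mathbf Q^+B$$

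is proportional to $F(z)$. It depends only on $s$, so it is also proportional to $F(\hat z)$, and it vanishes. Hence $\beta$ is constant and $\beta A=\beta$.

If $\beta_2\ne0$, then $\alpha=1$ and $\deg\mathbf y'=\deg\mathbf y+d_2>\deg\mathbf y$, which we excluded. So $\mathbf y'=\beta_1\mathbf yG$. If $\epsilon_1=0$, then $G$ is diagonal. If $\epsilon_1=1$, then $Q$ is the monic polynomial of least degree in the span of $Q,\tilde Q$. In both cases our normalizations give $\mathbf y'=\mathbf y$, and hence $N'=N$. Then $f'$ is a constant multiple of $f$, so $P'=P$.

**Continuation.** The set of $(b,w,\kappa)$ lying over $\Omega$ is connected, and the solutions form a covering of it with $D$ sheets. Section 3 treats all sheets over an open subset. By analytic continuation, $t\psi=\Lambda\psi$ on every sheet. In the same way, for indeterminates $\xi,\xi'$,

$$\det\nolimits_{\mathcal H_{N,M}}(\xi-t-\xi'H)=\prod(\xi-\Lambda-\xi'E)\qquad\text{over }\Omega.$$

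Pass to the limit at arbitrary $(u,\kappa)$. A solution $a$ of multiplicity $m_a$ is the limit of $m_a$ sheets. So $\prod_a(\xi-\Lambda_a-\xi'E_a)^{m_a}$ divides the determinant on $\mathcal H_{N,M}$.

We use induction on $M$ to show that this product is the determinant on $\mathcal K_{N,M}$. On the other summands of the sector, the eigenvalues of $t$ are $(-1)^j\Lambda'$, where $\Lambda'$ belongs to a solution of type $(N-2j,M-i-j)$. We have just shown that these differ from every $\Lambda_a$ at a generic point of the irreducible curve (4). So the product divides the determinant on $\mathcal K_{N,M}$. The degrees agree by section 4, and we arrive at the following result.

**Theorem 1.** *Let $u,\kappa_\uparrow,\kappa_\downarrow$ be nonzero complex numbers, and let $2M\le N\le L$. Then*

$$\det\nolimits_{\mathcal K_{N,M}}(\xi-t-\xi'H)=\prod_a(\xi-\Lambda_a-\xi'E_a)^{m_a},\tag{27}$$

*where $a$ runs over all solutions of (19)–(20) of type $(N,M)$. Different solutions give different functions $\Lambda_a$.*

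## 6 Norm of the Bethe wave function

In this section we compute $(\psi^*,\psi)$. Following Korepin [20], we give each electron its own length parameter. We then determine the dependence on these parameters from its zeros.

**Summation.** Let $\Sigma^+(\zeta_1,\dots,\zeta_r)$ be the sum of $\prod_i\zeta_i^{x_i}$ over $0<x_1<\dots<x_r$. Let $\Sigma^-$ be the sum over $x_1<\dots<x_r\le0$. Both are continued as rational functions. For $L\ge0$,

$$\sum_{1\le x_1<\dots<x_r\le L}\prod_i\zeta_i^{x_i}=\sum_{j=0}^r\Sigma^+(\zeta_1,\dots,\zeta_j)\,\Sigma^-(\zeta_{j+1},\dots,\zeta_r)\,\theta_j^L,\tag{28}$$

where $\theta_j=\zeta_{j+1}\cdots\zeta_r$. This follows by partial fractions from the generating function in $L$, which is $(1-y)^{-1}\prod_{j=0}^{r-1}y\theta_j/(1-y\theta_j)$.

At $L=0$, (28) says that the unitriangular matrices with entries $\Sigma^\pm(\zeta_{i+1},\dots,\zeta_j)$ are mutually inverse. Multiplying them in the other order gives

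$$\sum_{j=0}^r\Sigma^-(\zeta_1,\dots,\zeta_j)\,\Sigma^+(\zeta_{j+1},\dots,\zeta_r)=0\qquad(r\ge1).\tag{29}$$

Apply (28) to each pattern of occupied sites, for arbitrary parameters $(k,\lambda)$ and $(k',\lambda')$. We get

$$(\psi'^*,\psi)=\sum_{|I|=|J|}C_{IJ}\,(z_I/z'_J)^L,\tag{30}$$

where $I,J$ label the momenta in the factor $\Sigma^-$. The $C_{IJ}$ do not depend on $L$. Besides the poles of (8), they have at most simple poles on the divisors $z_{I'}=z'_{J'}$ with $|I'|=|J'|$.

**Only the poles $z_i=z_j'$ occur.** By (11), the part of (7) with a given $I$ is a sum of products of two wave functions, each obeying (11). It is therefore enough to treat the pairing $Z$ on the half-line $x\ge1$ of two such functions with $n$ electrons. The other half-line is treated in the same way. We work in the region of convergence and use induction on $n$.

By translation, $(1-\prod_jz_j/z_j')Z$ is the sum over configurations with site $1$ occupied. This is a combination of half-line pairings with fewer electrons. So the only possible new pole is $\prod_jz_j=\prod_jz_j'$.

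By the Schrödinger equation, $(E-E')Z$ is a sum of hopping terms across the bond $(0,1)$. This is also a combination of pairings with fewer electrons. For $n\ge2$, the function $E-E'$ does not vanish identically on the irreducible divisor $\prod_jz_j=\prod_jz_j'$. Hence the new pole is absent.

**Separate lengths.** Define

$$\mathcal S(a,a')=\sum_{I,J}C_{IJ}\,a_I/a'_J,\qquad a_j'=a_je^{iX_j(k_j'-k_j)},$$

with free variables $a_j\ne0$ and $X_j$. Work near a regular point of the diagonal $(k',\lambda')=(k,\lambda)$.

The residue of (30) at $k_j'=k_j$ vanishes for every $L$. Separating the distinct exponentials in $L$, we see that the residue of $\mathcal S$ vanishes whenever $a_j'=a_j$. So $\mathcal S$ is holomorphic.

Its value $\mathcal N(X)$ on the diagonal is the derivative $\partial_{k_1'}\cdots\partial_{k_N'}$ of $\mathcal S\prod_j(k_j'-k_j)$. Thus $\mathcal N$ has degree at most one in each $X_j$. The coefficient $c$ of $X_1\cdots X_N$ comes from $I=J=\{1,\dots,N\}$ and does not depend on $a$. For $a_j=z_j^L$ and $X_j=L$ we have $\mathcal N=(\psi^*,\psi)$.

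To find $c$, take real $k$ and let $L\to\infty$. Terms with two different permutations, and terms with a doubly occupied site, are $O(L^{N-1})$. Hence

$$c=\frac1{N!}\sum_\pi(\varphi_\pi^*,\varphi_\pi),$$

and this extends analytically to complex $k$. When (10) holds, $c$ is given by (14).

**Zeros.** Suppose that (10) holds and that $\det\partial\vartheta/\partial\lambda\ne0$. Solve (10) locally for $\lambda(k)$, and put $\Gamma_{jm}=-i\,d\log\tau_j/dk_m$. Take $\lambda'=\lambda(k')$, $a_j=\tau_j(k)$ and $a_j'=\tau_j(k')$.

In each term of $\mathcal S$, apply (12) $|I|$ times to each of the two wave functions. This moves the electrons of $\Sigma^-$ in front of those of $\Sigma^+$ and absorbs the factor $a_I/a_J'$. The twists and the signs cancel between the two functions. By (29), $\mathcal S=0$.

Now let $k'\to k$ in a direction $\xi$ with all $\xi_j\ne0$. We obtain

$$\mathcal N(X)=0\qquad\text{for }X_j=(\Gamma\xi)_j/\xi_j.\tag{31}$$

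The polynomial $\det(\mathrm{diag}X-\Gamma)$ vanishes at the same points. So does $\mathcal D=\mathcal N-c\det(\mathrm{diag}X-\Gamma)$, which has no term $X_1\cdots X_N$.

Assume that the directed graph of nonzero entries of $\Gamma$ is strongly connected. If $\mathcal D\ne0$, choose a monomial $X_I$ of highest degree in it. Let $n_j$ be the length of a shortest path from $j$ to the complement of $I$. Take $\xi_j=t_j\delta^{n_j}$ with generic $t_j$, and let $\delta\to0$. Then $X_j$ has exact order $\delta^{-1}$ for $j\in I$ and stays bounded otherwise. The monomial $X_I$ dominates all others, which is impossible. Hence $\mathcal D=0$.

By the Schur complement formula, $\mathcal D=0$ means that $\mathcal N(X)=K\det\partial(\chi,\vartheta)/\partial(k,\lambda)$, with $L$ replaced by $X_j$ in $\chi_j$.

**Removal of the two assumptions.** For $M=0$, the norm on solutions is $L^N$, as required. Let $M\ge1$. Since $2M\le N$, interpolation at the points $\lambda_l\pm iu$ shows that (10) imposes $M$ independent linear conditions on the coefficients of $\Phi$. So the solutions $(\Phi,\lambda,u,\kappa)$ of (10) form a connected manifold.

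Each assumption fails only on an analytic subset. Both hold at weak coupling, since by (16) the graph contains the edges $l\to j$ and $j\to l$ for all $l\le M<j$. They therefore hold on a dense set, and the formula for $\mathcal N(X)$ extends by continuity to all regular points. Setting $X_j=L$ gives the result.

**Theorem 2.** *For every regular solution of (9)–(10), with arbitrary twists,*

$$(\psi^*,\psi)=(2u)^M\prod_{l<m}\Big(1+\frac{4u^2}{(\lambda_l-\lambda_m)^2}\Big)\det\frac{\partial(\chi_1,\dots,\chi_N,\vartheta_1,\dots,\vartheta_M)}{\partial(k_1,\dots,k_N,\lambda_1,\dots,\lambda_M)}.\tag{32}$$

## 7 Eigenvectors and simple spectrum

In this section we attach a nonzero eigenvector to every solution, including the singular ones. Let $\Delta$ denote the Vandermonde product, and put $\Psi=\psi/\Delta(z)$ and $\Psi^*=\psi^*/\Delta(z)$.

**Extension to singular roots.** Put $\Pi=\prod_{l,m}(\lambda_l-\lambda_m+2iu)$. By (22),

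$$\prod_l\Phi(\lambda_l+iu)=(-\kappa_\uparrow)^M\,\Pi\prod_lR(\lambda_l),$$

and the last product is nonzero because $Q$ and $R$ are coprime.

The vector $\phi=\varphi_{\rm id}\prod_l\Phi(\lambda_l+iu)$ is polynomial in the $s_j$ and in the coefficients of $Q$. It vanishes when $\lambda_1=s_j+iu$ and $\lambda_2=s_j-iu$. Indeed, a nonzero term must attach $\lambda_1$ to a place $\le j$ and $\lambda_2$ to a place $\ge j$. By (8) it then contains the factor $\lambda_1-\lambda_2-2iu=0$.

Expand $\phi$ in the monomials $\prod_js_j^{n_j}$ with $0\le n_j\le N-j$, with coefficients symmetric in the $s_j$. By (21), these coefficients become polynomials in $(Q,R,r,u,\kappa)$.

At a generic point of the hypersurface $\Pi=0$, one pair of roots of $Q$ differs by $2iu$, and $\Phi$ vanishes at their midpoint. The roots of $\Phi$ are simple there, because a small generic $R$ splits the one double root of $rQ^+Q^-$. Since $\phi$ vanishes for all $N!$ orderings of these roots, every coefficient vanishes. As $\Pi$ has no repeated factor for $u\ne0$, it divides every coefficient.

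So $\varphi_{\rm id}$ is represented by a polynomial in the $s_j$ with holomorphic coefficients, and $\varphi_\pi$ arises by permuting the $s_j$. The sum (7) is then antisymmetric in $z$, and hence divisible by $\Delta(z)$. Therefore $\Psi$ extends holomorphically in $(P,Q,R,r,u,\kappa)$ near every solution. The substitution $*$ gives the same for $\Psi^*$.

**The Jacobian.** Let $J$ be the Jacobian of (23). We compute it over $\Omega$, up to nonzero numerical constants.

First consider the map $(Q,R,r)\mapsto W_{12}$. A variation of $r$ changes only the quotient by $Q^+Q^-$, so we need only the remainder. Passing to its values at the points $\lambda_l\pm iu$ contributes the factor $1/(\Delta(\lambda)^2\Pi)$. The change from the coefficients of $Q,R$ to the variables $\lambda_l,R(\lambda_l)$ has Jacobian $\pm1$. Logarithmic differentiation of (22) then gives for this map the Jacobian

$$\frac1{\Delta(\lambda)^2\Pi}\prod_l\frac{\Phi(\lambda_l+iu)\Phi(\lambda_l-iu)}{R(\lambda_l)}\,\det\frac{\partial\vartheta}{\partial\lambda}\ \propto\ (\kappa_\uparrow\kappa_\downarrow)^M\prod_lR(\lambda_l)\;K\det\frac{\partial\vartheta}{\partial\lambda}.$$

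On $W_{12}=\Phi$, the remaining equations take the values $z_j^L-\tau_j$ at the roots of $P$. They contribute $\Delta(z)^{-2}\prod_jz_j^{L-1}\det(L-\Gamma)$. By Theorem 2,

$$J=\varepsilon\,(\Psi^*,\Psi),\qquad\varepsilon=\mathrm{const}\cdot(\kappa_\uparrow\kappa_\downarrow)^M\prod_lR(\lambda_l)\prod_jz_j^{L-1}\ne0.\tag{33}$$

Over $\Omega$, (5) shows that $\Psi^*$ is a left eigenvector of $t$. Its eigenvalue is $\Lambda$, because $(\Psi^*,\Psi)\ne0$ there. By continuity, (33) and the left and right eigenvalue equations hold for all solutions.

**The vector does not vanish.** Let $a$ be a solution, and let $\mathcal O$ be the local algebra of (23) at $a$. Its dimension is $m_a$. By section 5 we can choose $(b,w)$ so that $\Lambda_a$ has algebraic multiplicity exactly $m_a$ on $\mathcal H_{N,M}$. Its spectral projector has rank $m_a$, and its range lies in $\mathcal K_{N,M}$.

Perturb the parameters generically into $\Omega$. By (33) the projector becomes

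$$\sum\varepsilon\,\Psi\otimes\Psi^*/J,$$

summed over the $m_a$ nearby solutions. In the limit, such a sum is the Grothendieck residue, which is a linear functional on $\mathcal O$ [22, chapter 5].

The limiting matrix has entries $\mathrm{Res}(\varepsilon\Psi_x\Psi_y^*)$ and rank $m_a$. So the components $\Psi_x$ span $\mathcal O$. They cannot all lie in its maximal ideal, and hence $\Psi_a\ne0$.

**The hermitian case.** Let $u$ be real and $|\kappa_\sigma|=1$. Complex conjugation of $k$ and $\lambda$ maps a solution $a$ to a solution $a'$, with $\tilde Q$ replaced by $-\overline{\kappa_\uparrow\kappa_\downarrow\tilde Q}$. By (7), (8) and continuity, $\overline{\Psi_a}$ is a nonzero multiple of $\Psi^*_{a'}$.

Hence $(\Psi^*_{a'},\Psi_a)\ne0$. This forces $\Lambda_{a'}=\Lambda_a$, so $a'=a$ by Theorem 1. Now (33) gives $J\ne0$, that is, $m_a=1$. Left and right eigenvectors with different eigenvalues are orthogonal. We have reached the final result.

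**Theorem 3.** *For every solution $a$ of (19)–(20), $\Psi_a$ is a nonzero vector in $\mathcal K_{N,M}$, with $t\Psi_a=\Lambda_a\Psi_a$ and $H\Psi_a=E_a\Psi_a$. If $U\ne0$ is real and $|\kappa_\uparrow|=|\kappa_\downarrow|=1$, then:*

1. *all solutions are simple and self-conjugate, and their number is exactly (6);*
2. *the vectors $\Psi_a$ form an orthogonal basis of $\mathcal K_{N,M}$;*
3. *the transfer matrices have simple joint spectrum on $\mathcal K_{N,M}$.*

For a regular solution in the hermitian case, self-conjugacy gives $\bar\psi=(-1)^{M'}\psi^*$, where $M'$ is the number of complex conjugate pairs of momenta. So for $\kappa_\sigma=1$, equation (32) is the formula conjectured in [12]. The extra factor $N!$ there comes from summing over unordered coordinates.

## 8 Concluding remarks

We have shown that the eigenvalue formula of Shastry and of Yue and Deguchi, evaluated on the solutions of (19)–(20), gives the whole spectrum of both models up to symmetry. For the periodic chain of even length, the Bethe vectors and their $SO(4)$ descendants span all $4^L$ states for every real $U\ne0$.

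The singular solutions cannot be left out. Take the periodic chain with even $L\ge6$, real $u\ne0$, $N=6$ and $Q=s(s^2+u^2)$. The equation

$$e^{ikL}=\frac{(\sin k+iu)(\sin k+2iu)}{(\sin k-iu)(\sin k-2iu)}$$

has at least two solutions $k_1,k_2$ in $(0,\pi)$, since the phase of its right side returns to $0$ at $k=\pi$. Take the momenta $0,\pi,\pm k_1,\pm k_2$.

The left side of (19) maps even polynomials $\tilde Q$ of degree at most $4$ injectively to $s^2$ times such polynomials. It is therefore onto, and (19) has an even solution. Condition (20) holds at $z=\pm1$ by parity, and at the other four roots as in section 4. The resulting multiplet has $\lambda=0,\pm iu$, and by Theorem 1 no regular solution produces it.

We have not determined where the roots lie, so our results say nothing about the validity of the string hypothesis. For complex parameters, multiplicities larger than one are not excluded. Open boundaries would require a reflection version of (25).
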